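\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks=true,urlcolor=black,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assumption}{Assumption}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\PB}{\overline{\mathbf{P}}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\avg}{avg}

\begin{document}

\title[Polynomial fluctuations in planar FPP]{Polynomial fluctuations for first-passage percolation on the square, tube, and torus without a curvature assumption}
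\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Consider first-passage percolation on $\Z^2$ with i.i.d.\ weights that have an exponential moment and an almost everywhere continuous density, such as exponential weights. Damron, Houdr\'e and \"Ozdemir gave a polynomial lower bound for the fluctuations of the time to cross an $n$ by $n$ square or tube, assuming a curvature property of the limit shape that remains unproved. We show that these fluctuations are at least of order $n^\kappa$ for some $\kappa>0$, with no assumption on the limit shape. The same holds for the torus, so the variance of the torus passage time diverges. It also holds for the point-to-point passage time in every direction, where the known bound was $\sqrt{\log n}$. The proof shows that a concentrated passage time would make the position of the geodesic nearly independent of the weights on either side of a vertical line, and then uses the resulting entropy bound to construct a resampling that lowers the passage time too often.
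\end{abstract}

\maketitle

\section{Introduction}

This paper concerns lower bounds for fluctuations in planar first-passage percolation (FPP). Give the nearest neighbor edges of $\Z^2$ i.i.d.\ nonnegative weights $(t_e)$. The time $T(\Gamma)$ of a path $\Gamma$ is the sum of its weights, counted with multiplicity, and $T(z,z')$ is the least time of a path from $z$ to $z'$. The passage time of the square is
\[
T_n^{\rm sq}=\min\{T(\Gamma):\Gamma\subset[0,n]^2\text{ joins }\{0\}\times[0,n]\text{ to }\{n\}\times[0,n]\}.
\]
For the tube and the torus, put i.i.d.\ weights with the same law on the edges of $(\Z/n\Z)^2$, lift them to a periodic environment on $\Z^2$, and write $T^{(n)}$ for the resulting passage time. Then
\[
T_n^{\rm tube}=\min_{y,y'\in\Z}T^{(n)}((0,y),(n,y')),\qquad
T_n^{\rm tor}=\min_{y\in\Z}T^{(n)}((0,y),(n,y)).
\]
These are the three variables studied by Damron, Houdr\'e and \"Ozdemir \cite{DHO}. Their weights are exponential. We work throughout under the following condition, which also covers uniform and gamma weights.

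\begin{assumption}\label{weights}
The law of $t_e$ has a density that is continuous at Lebesgue almost every point, and $\EE e^{bt_e}<\infty$ for some $b>0$.
\end{assumption}

We measure fluctuations as in \cite{DHO}; see also \cite{DHHX}.

\begin{definition}\label{fluct}
A sequence $(X_n)$ has fluctuations of at least order $f(n)$ if, for some $c>0$ and every large $n$, one can find $a_n$ and $b_n\ge a_n+cf(n)$ for which both $\PP(X_n\le a_n)$ and $\PP(X_n\ge b_n)$ exceed $c$.
\end{definition}

This is stronger than a lower bound of order $f(n)^2$ on the variance.

For the point-to-point time, Newman and Piza \cite{NP} proved $\operatorname{Var}T(0,\bv)\ge c\log|\bv|$. Fluctuations of order $\sqrt{\log|\bv|}$ were obtained by Pemantle and Peres \cite{PP} for exponential weights, and in \cite{C,BC,DHHX} for more general ones. Polynomial bounds have required information about the time constant, which is the norm $g$ on $\mathbf R^2$ given by $g(z)=\lim_n \EE T(0,nz)/n$ for $z\in\Z^2$. Newman and Piza obtained such a bound in the directions in which the unit ball of $g$ is curved. Such directions exist, but no prescribed direction is known to be one of them. In the direction $\be_1$, the condition reads as follows.

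\begin{assumption}\label{curv}
There is $c>0$ such that $g(\be_1+\theta\be_2)\ge g(\be_1)+c\theta^2$ for all $\theta$ near $0$.
\end{assumption}

Under Assumption~\ref{curv}, the main theorem of \cite{DHO} says that $T_n^{\rm sq}$ and $T_n^{\rm tube}$ have fluctuations of at least order $n^{1/8-\epsilon}$ for exponential weights. Dembin and Elboim \cite{DE}, again assuming curvature, proved $\operatorname{Var}T_n^{\rm sq}\ge cn^{1/4-\epsilon}$ for two-point weights and for absolutely continuous weights with an exponential moment. For the torus, \cite{DHO} gives divergence of the central moments of order greater than $12$ under the same assumption, and leaves open the divergence of the variance \cite[Question~16]{ADH}. Assumption~\ref{curv} is not known for any weight distribution. Strict convexity of the exponential limit shape was announced recently \cite{O}, but that statement has no quadratic rate. In rotationally invariant continuum models curvature is automatic and more is known; see \cite{BSS}, and \cite{S} for an account of recently proposed sharp bounds.

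Our main result removes the curvature assumption and includes the torus.

\begin{theorem}\label{main}
Under Assumption~\ref{weights} alone, there is $\kappa>0$ such that $T_n^{\rm sq}$, $T_n^{\rm tube}$ and $T_n^{\rm tor}$ all have fluctuations of at least order $n^\kappa$. In particular, their variances are at least $cn^{2\kappa}$ for large $n$.
\end{theorem}

The same proof improves the logarithmic bounds of \cite{NP,PP} in all directions.

\begin{theorem}\label{point}
Under Assumption~\ref{weights} alone, there are $\kappa,c>0$ such that for every $\bv\in\Z^2$ with $|\bv|$ large, there is a number $a_\bv$ with
\[
\PP(T(0,\bv)\le a_\bv)\ge c\quad\text{and}\quad\PP(T(0,\bv)\ge a_\bv+|\bv|^\kappa)\ge c.
\]
\end{theorem}

\begin{remark}
The exponent $\kappa$ that our proof gives is small and depends on the weight distribution, and we do not compute it. We do not obtain the conditional exponent $1/8$ without curvature, nor the predicted exponent $1/3$. We also do not treat weights with atoms.
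\end{remark}

The proof is by contradiction. Suppose that the passage time is concentrated in a window of length $n^{o(1)}$. Then the height at which the geodesic leaves a vertical line cannot be guessed from the weights on one side of the line, since otherwise we could lower the guessed edges at little cost in entropy. So conditioning on this height adds to the weights on one side a drift of very small energy. Removing the drift in a slab makes the weights independent again, and raises the time of the path by an amount $d$. We have no useful estimate for $d$, and we do not need one. At a suitable scale, a fixed fraction of $d$ is collected in a much thinner slab, and there a large multiple of the drift, applied downward, more than repays $d$. This new drift still has small energy, so it can be hidden by placing the thin slab at random. The result looks like an independent resampling of the wide slab but lowers the passage time, which is impossible.

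Several ingredients are borrowed. Perturbing the weights at a small cost in total variation is the method of Chatterjee \cite{C}, and Gaussian versions of it appear in \cite{DEP,DE}. The logarithmic gain in \eqref{G4} below is the mechanism behind \cite{NP,C}. The drift is F\"ollmer's \cite{Fo,L}, and the estimate that hides it is a truncated second moment bound of the kind used for multiplicative chaos \cite{B}.

One of our lemmas also shows that, if curvature is assumed, the torus satisfies the bound proved in \cite{DHO} for the square and tube.

\begin{theorem}\label{torus}
Under Assumptions~\ref{weights} and~\ref{curv}, $T_n^{\rm tor}$ has fluctuations of at least order $n^{1/8-\epsilon}$ for every $\epsilon>0$.
\end{theorem}

\subsection{Outline of the paper}

In Sec.~\ref{sec: geometry}, we couple the weights to Gaussian variables and show that a geodesic crosses most vertical lines in a simple way. In Sec.~\ref{sec: cut}, we assume that the passage time is concentrated. We then split it into a left and a right part at a typical line, and bound the information that each side has about the crossing (Prop.~\ref{prop: cut}). The resampling inequality, Prop.~\ref{prop: resample}, is the main step and is proved in Sec.~\ref{sec: resample}. Two applications of it give Thms.~\ref{main} and~\ref{point} in Sec.~\ref{sec: proofs}, where we also prove Thm.~\ref{torus}. The appendix contains the lemmas on drifts that are used in Sec.~\ref{sec: resample}.

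\section{Coupling and geometry of geodesics}\label{sec: geometry}

In this section we put the four passage times in a common setting and control the backtracking of their geodesics. ``With high probability'' means with probability tending to one as $n\to\infty$.

We begin with the coupling. Let $f$ be the density of $t_e$, and let $f_k$ be the step function whose value on each dyadic interval of length $2^{-k}$ is the infimum of $f$ there. Then $f_k\uparrow f$ almost everywhere, so $f=f_0+\sum_{k\ge1}(f_k-f_{k-1})$ is a mixture of uniform densities on intervals of length at most one. We may therefore write
\[
t_e=\alpha_e+\beta_e\Phi(\xi_e),
\]
where the pairs $(\alpha_e,\beta_e)\in[0,\infty)\times(0,1]$ are i.i.d., the $\xi_e$ are independent standard normal variables that are independent of these pairs, and $\Phi$ is the standard normal distribution function. We use the same notation for the periodic environment. We write $\omega=(\alpha,\beta,\xi)$, and only $\xi$ will ever be modified. Set $\lambda_e=\beta_e\Phi'(\xi_e)\in(0,1]$. The weight is increasing in $\xi_e$, and for all real $h$,
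\begin{equation}\label{taylor}
t_e(\xi_e+h)-t_e(\xi_e)\le\lambda_eh+h^2,\qquad |t_e(\xi_e+h)-t_e(\xi_e)|\le\min\{1,|h|\}.
\end{equation}

The first lemma collects standard estimates. Put $\ell_0=\lceil e^{\sqrt{\log n}}\rceil$.

\begin{lemma}\label{lem: standard}
Fix $\eta,\epsilon\in(0,1/4]$. There are $c_\eta,C>0$ such that with high probability, in either environment, the following hold for all vertices $z\in[-n^2,n^2]^2$ and all integers $\ell\in[\ell_0,n^{1-\epsilon}]$.
\begin{enumerate}
\item[(a)] A self-avoiding path from $z$ with $k\in[\ell_0,n^2]$ edges has at most $\eta k$ edges with $\min\{t_e,\lambda_e\}<c_\eta$. Every edge at $z$ has weight at most $\log^2n$.
\item[(b)] A path from $z$ to $z'$ with at most $\ell$ edges has time at least $g(z'-z)-\ell^{1/2+\epsilon}$.
\item[(c)] If $\|z'-z\|_1\le\ell$, some path from $z$ to $z'$ with at most $C\ell$ edges has time at most $g(z'-z)+\ell^{1/2+\epsilon}$.
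\end{enumerate}
\end{lemma}

\begin{proof}
By splitting paths, it is enough to prove the first part of (a) for $\ell_0\le k<2\ell_0$ and $z\in[-2n^2,2n^2]^2$. For given $z$ and $k$ it fails with probability at most
\begin{equation}\label{peierls}
4^k2^k\,\PP(\min\{t_e,\lambda_e\}<c_\eta)^{\eta k}\le2^{-k}
\end{equation}
if $c_\eta$ is small. The second part follows from the exponential moment.

In the i.i.d.\ environment, the results of Alexander \cite[Thm.~3.2]{A} and Talagrand \cite[Prop.~8.3]{T} give, for $z\ne0$ and $u\ge0$,
\[
|\EE T(0,z)-g(z)|\le C|z|^{1/2}\log(1+|z|),\qquad
\PP\big(|T(0,z)-\EE T(0,z)|\ge u|z|^{1/2}\big)\le Ce^{-cu}.
\]
Use these for the times, and \eqref{peierls} to bound the number of edges of a geodesic. It follows that for given $z$ and $\ell$, (b) and (c) fail with probability at most $C\ell^2e^{-c\ell^\epsilon}$. They involve only edges within distance $C\ell=o(n)$ of $z$, so the bound also holds in the periodic environment. All these probabilities are smaller than every power of $n$, and a union bound finishes the proof.
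\end{proof}

Cutting a path, or a line segment, into pieces of length of order $\ell$ gives the following consequences for starting points $z$ with $|z|=O(n)$.
\begin{enumerate}
\item[(P1)] A self-avoiding path from $z$ with time $O(n)$ has $O(n)$ edges.
\item[(P2)] A path from $z$ to $z'$ with $O(n)$ edges has time at least $g(z'-z)-O(n\ell^{\epsilon-1/2})$.
\item[(P3)] If $|z'-z|=O(n)$, some path from $z$ to $z'$ stays within distance $O(\ell)$ of the segment $[z,z']$ and has time at most $g(z'-z)+O(n\ell^{\epsilon-1/2})$.
\end{enumerate}

From now on, $X_n=X_n(\xi)$ is one of $T_n^{\rm sq}$, $T_n^{\rm tube}$, $T_n^{\rm tor}$ and $T(0,\bv)$. In the last case we may assume by symmetry that $\bv=(n,v_n)$ with $0\le v_n\le n$. In the other cases we put $\bv=n\be_1$. Let $\gamma$ be a geodesic for $X_n$, chosen by a fixed measurable rule. By (P1) and (P3), there is $C_0$ such that with high probability
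\begin{equation}\label{length}
X_n\le g(\bv)+O(n\ell^{\epsilon-1/2})\quad\text{and}\quad\#\gamma\le C_0n.
\end{equation}
We may therefore restrict the paths in the definition of $T(0,\bv)$ to $[-C_0n,C_0n]^2$, and we do so. This box is the \emph{domain} of the point-to-point problem. The domain is $[0,n]^2$ for the square and $[0,n]\times\Z$ for the tube, and there is no restriction for the torus.

On the torus we extend $\gamma$ to a doubly infinite path by translating it by multiples of $n\be_1$. Its time and its number of edges always refer to one period. The extension is self-avoiding. Otherwise its projection to the cylinder $(\Z/n\Z)\times\Z$ would split into at least two simple cycles, possibly of length two. One of them would have nonzero winding number, hence winding number $\pm1$, and it would have a smaller time than $\gamma$.

\emph{Column} $x$ is the line $\{x\}\times\Z$. \emph{Layer} $x$ consists of the vertical edges in column $x$ and the horizontal edges between columns $x-1$ and $x$. For the square, tube, and torus, $X_n$ is a function of the weights in layers $1,\dots,n$, and we regard only these as variables. In all four problems each layer then carries $O(n)$ independent variables. Let $\F_x^-$ be generated by $(\alpha,\beta)$ and the variables $\xi_e$ in the layers $\le x$, and let $\F_x^+$ be generated by $(\alpha,\beta)$ and those in the layers $>x$.

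Let $\tau_x\le\tau_x'$ be the indices of the first and last visits of $\gamma$ to column $x$, and let $(x,Y_x)$ be the vertex of the last visit. Set
\[
\X=\Z\cap(n/3,2n/3],\qquad m=\lfloor n^{0.01}\rfloor.
\]
We call $x\in\X$ \emph{regular} if $\gamma$ visits column $x$ at most $(\log n)^{1/4}$ times, and
\[
\tau_x'-\tau_x\le\ell_0^2,\qquad \tau_{x+m}'-\tau_{x-m}\le m^2.
\]

\begin{proposition}\label{prop: regular}
With high probability, all but $o(n)$ elements of $\X$ are regular.
\end{proposition}

\begin{proof}
Take a linear functional $f(w)=f_1w_1+f_2w_2$ with $f\le g$ and $f(\bv)=g(\bv)$. By the symmetries of $g$ we may assume $f_1\ge f_2\ge0$, and $f_2=0$ when $\bv=n\be_1$. These symmetries also give $2f_1\ge g(\be_1)$ and
\[
g(w)\ge f_1|w_1|+f_2w_2\ge f(w)+g(\be_1)\max\{-w_1,0\}.
\]
Cut $\gamma$ into $O(n/\ell_0)$ pieces with at most $\ell_0$ edges each, and let $p_i$ be the first coordinate of the initial point of the $i$-th piece. On the torus, cut periodically and take all counts over one period. The values of $f$ on the displacements of the pieces add up to $g(\bv)$. So Lem.~\ref{lem: standard}(b) and \eqref{length} give
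\[
\sum_i\max\{p_i-p_{i+1},0\}=o(n).
\]
Hence, for all but $o(n)$ values of $x\in[1,n]$, the sequence $(p_i)$ crosses neither of the levels $x\pm(\ell_0+\frac12)$ from right to left. Moreover $\sum_x\#\{i:|p_i-x|\le\ell_0\}=O(n)$, so for all but $o(n)$ values of $x$ there are at most $\ell_0$ such indices $i$. Suppose that $x$ has both properties, and that the first and last visits to column $x$ lie in the pieces $i$ and $i'$. Then $p_i,\dots,p_{i'}$ are all within $\ell_0$ of $x$, and so $\tau_x'-\tau_x\le\ell_0^2$.

The total number of visits to the columns in $\X$ is $O(n)$. Since $\tau_x$ is increasing, we also have $\sum_{x\in\X}(\tau_{x+m}-\tau_{x-m})=O(mn)$. The other two conditions follow from these bounds by Markov's inequality, together with the estimate just proved for column $x+m$.
\end{proof}

\section{Splitting a concentrated passage time}\label{sec: cut}

In this section and the next we suppose, aiming at a contradiction, that along a subsequence
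\begin{equation}\label{conc}
\PP(a_n\le X_n\le a_n+\sigma_n)\to1
\end{equation}
for some $a_n$ and some $\sigma_n\ge1$. Except in Lem.~\ref{lem: strip}, we assume $\sigma_n=n^{o(1)}$. All limits are along this subsequence. We write $\avg_x$ for the average over $x\in\X$, and $\PB$ for probability when $x$ is uniform on $\X$ and independent of $\omega$. As usual, $H$ and $I$ denote entropy and mutual information.

A geodesic may cross a column more than once, so we record all of its crossings. Call the edges in the layers $\le x$ \emph{left edges}, and the others \emph{right edges}. If $x$ is regular, let
\[
Z_x=(z_0,\dots,z_{2k})
\]
list, in order, the vertices at which $\gamma$ switches between left and right edges. They lie in column $x$, and $z_{2k}=(x,Y_x)$. If $x$ is not regular, let $Z_x$ consist of $(x,Y_x)$ alone. For the tube and torus, we translate the list by a multiple of $n\be_2$ so that its last vertex has height in $[0,n)$.

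Given such a list $\zeta$, a \emph{left system} is a collection of edge-disjoint self-avoiding paths made of left edges. One of them, the \emph{main path}, joins some vertex $(x-m,y)$ to $z_0$, and the others join $z_{2i-1}$ to $z_{2i}$ for $1\le i\le k$. A \emph{right system} is made of right edges. Its main path joins $z_{2k}$ to some vertex $(x+m,y)$, and the others join $z_{2i-2}$ to $z_{2i-1}$. We require all these paths to lie in the domain and in $z_{2k}+[-m^2,m^2]^2$. Thus a system has $o(n)$ edges, and they carry distinct variables. Systems of both kinds exist for every value of $Z_x$: use pieces of $\gamma$ if $x$ is regular, and horizontal segments if it is not.

We will choose functions $\phi_x^-$ and $\phi_x^+$ of the height $y$ that are measurable with respect to $\F_{x-m}^-$ and $\F_{x+m}^+$ respectively. They stand for the time spent far from column $x$. We then define
\[
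A_x^\pm(\zeta,\xi)=\min_\pi\big[\phi_x^\pm(y)+T(\pi)\big],
\]
where $\pi$ ranges over the left systems for the sign $-$ and over the right systems for the sign $+$. For fixed $\zeta$, the variable $A_x^\pm(\zeta,\xi)$ is $\F_x^\pm$-measurable. The main result of the section is the following.

\begin{proposition}\label{prop: cut}
For both signs,
\begin{equation}\label{info}
\avg_xI(Z_x;\F_x^\pm)=o(\log n).
\end{equation}
Furthermore, the functions $\phi_x^\pm$ can be chosen so that, with $\PB$-probability tending to one, every $\xi'$ that differs from $\xi$ only in the layers $(x-m,x+m]$ satisfies
\begin{equation}\label{cut}
X_n(\xi')-X_n(\xi)\le\sum_\pm\big[A_x^\pm(Z_x,\xi')-A_x^\pm(Z_x,\xi)\big]+2.
\end{equation}
Here and below, $Z_x$ is computed in the original environment.
\end{proposition}

\subsection{Sets that the geodesic avoids}

The proof needs two lemmas. The first says that $Y_x$ cannot be guessed from one side. In it, heights are read modulo $n$ for the tube and torus.

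\begin{lemma}\label{lem: predict}
Fix $b\in(0,1)$ and a sign. For $x\in\X$, let $\mathcal H_x$ be an $\F_x^\pm$-measurable set of at most $n^{1-b}$ heights. Then $\PB(Y_x\in\mathcal H_x)\to0$.
\end{lemma}

\begin{proof}
For each $x\in\X$ and $y\in\mathcal H_x$, mark the edge from $(x,y)$ to $(x+1,y)$ if the sign is $-$, and the edges of layer $x$ at $(x,y)$ if the sign is $+$. Each $x$ with $Y_x\in\mathcal H_x$ then gives a different marked edge of $\gamma$. Obtain $\xi'$ from $\xi$ by subtracting $\delta=n^{-1+b/4}$ on the marked edges.

Order the layers from left to right for the sign $-$, and from right to left for the sign $+$. Given $(\alpha,\beta)$, the marks in a layer are determined by the earlier layers of $\xi$, and so, by induction, by those of $\xi'$. By the chain rule, the relative entropy of the new environment with respect to the old one is $O(\delta^2n^{2-b})=o(1)$. Pinsker's inequality and \eqref{conc} show that $X_n(\xi')\ge X_n(\xi)-\sigma_n$ with high probability.

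Fix $\eta>0$. By Lem.~\ref{lem: standard}(a) and \eqref{length}, there is $c>0$ such that with high probability at most $\eta n$ edges of $\gamma$ have $\lambda_e<c$. If in addition $Y_x\in\mathcal H_x$ for at least $2\eta n$ values of $x$, then \eqref{taylor} gives
\[
X_n(\xi)-X_n(\xi')\ge\eta n(c\delta-\delta^2)>\sigma_n.
\]
So the probability of having that many values of $x$ tends to zero.
\end{proof}

The second lemma is needed only for the torus. It concerns a strip whose position is not known in advance. Perturbation in strips is also used in \cite{DE}. The count of preimages below is in the spirit of Nazarov's bound on Gaussian perimeter \cite{N}.

\begin{lemma}\label{lem: strip}
Let $X_n=T_n^{\rm tor}$, and let $w\in[1,n]$ and $\theta\in\mathbf R$ be deterministic, possibly depending on $n$. If \eqref{conc} holds with $\sigma_n=o(\sqrt{n/w}/\log n)$, then
\[
\frac1n\sup_{y\in\mathbf R}\#\{x\in\X:|Y_x-\theta x-y|\le w\}\to0\quad\text{in probability}.
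\]
\end{lemma}

\begin{proof}
For $0\le i<n/w$, let $S_i$ be the set of torus edges $\{(x,y),(x+1,y)\}$ with $x\in\X$ for which the residue of $y-\theta x$ in $[0,n)$ belongs to $[iw,(i+1)w)$. These sets are disjoint and have at most $nw$ elements each. Any one strip in the statement meets at most five of them. Fix $\eta>0$, take $c$ as in the last proof, and put $\delta=(\sqrt{nw}\log n)^{-1}$. Let $E_i$ be the event that
\[
a_n\le X_n\le a_n+\sigma_n,\qquad\#\gamma\le C_0n,\qquad\Big|\sum_{e\in S_i}\xi_e\Big|\le\delta^{-1},
\]
and that $\gamma$ has at least $\eta n$ edges in $S_i$ with $\lambda_e\ge c$. The displayed conditions hold for all $i$ with high probability. So the supremum in the statement exceeds $10\eta n$ with probability at most $\sum_i\PP(E_i)+o(1)$.

Let $E_i'$ be the image of $E_i$ under subtraction of $\delta$ on $S_i$. Comparing Gaussian densities gives $\PP(E_i')\ge e^{-2}\PP(E_i)$. Since $\sigma_n=o(n\delta)$, each configuration in $E_i'$ has a loop, admissible for $T_n^{\rm tor}$, with at most $C_0n$ steps and time at most $a_n-c\eta n\delta/2$. If the configuration also belongs to $E_j'$, then adding $\delta$ on $S_j$ raises the time of this loop to at least $a_n$. By \eqref{taylor}, the loop has at least $c\eta n/2$ steps in $S_j$. There are at most $2C_0/(c\eta)$ such $j$. Therefore
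\[
\sum_i\PP(E_i)\le e^2\sum_i\PP(E_i')\le\frac{2e^2C_0}{c\eta}\PP(X_n<a_n)\to0.\qedhere
\]
\end{proof}

\subsection{Proof of Prop.~\ref{prop: cut}}

We start with \eqref{info}, reading $Y_x$ modulo $n$ in the periodic problems. Fix $b\in(0,1)$ and let $\mathcal H_x=\{y:\PP(Y_x=y\mid\F_x^\pm)\ge n^{b-1}\}$. By Lem.~\ref{lem: predict},
\[
\avg_xH(Y_x\mid\F_x^\pm)\ge\PB(Y_x\notin\mathcal H_x)(1-b)\log n=(1-b-o(1))\log n.
\]
Since $Y_x$ takes $O(n)$ values and $b$ is arbitrary, $\avg_xI(Y_x;\F_x^\pm)=o(\log n)$. The list $Z_x$ has at most $(\log n)^{1/4}$ entries, all within $\ell_0^2$ of the last one. So $H(Z_x\mid Y_x)=O((\log n)^{3/4})$, and \eqref{info} follows.

We turn to \eqref{cut}. By Prop.~\ref{prop: regular}, we may assume that $x$ is regular. For the square, the tube and the point-to-point problem, let $\phi_x^-(y)$ be the least time from the source (the left side or the origin) to $(x-m,y)$ in the domain, using the layers $\le x-m$. Let $\phi_x^+(y)$ be the least time from $(x+m,y)$ to the target, using the layers $>x+m$. The part of $\gamma$ between $\tau_{x-m}$ and $\tau_{x+m}'$ is the union of a left and a right system, so $\sum_\pm A_x^\pm(Z_x,\xi)\le X_n(\xi)$. Conversely, any left and right systems concatenate to a path, so $X_n(\xi')\le\sum_\pm A_x^\pm(Z_x,\xi')$. This proves \eqref{cut} in these three cases.

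On the torus the path must close up, so the time spent far from column $x$ depends on $Y_0$. We will show that near $Y_x$ this dependence is almost an additive constant. Put $j=x-m$, and let $F(a,y)$ be the least time from $(0,a)$ to $(j,y)$ using the layers $1,\dots,j$. Let $F^+(a,y)$ be the least time from $(n,a)$ to $(x+m,y)$ using the layers $x+m+1,\dots,n$. Let $Y'$ be the height of the first visit of $\gamma$ to column $n$.

Regularity implies $\tau_0'<\tau_{x-m}$ and $\tau_{x+m}'<\tau_n$. By periodicity, the part of $\gamma$ between $\tau_n$ and $\tau_n'$ therefore stays strictly between the columns $x+m$ and $n+x-m$, and its time is the same for $\xi$ and $\xi'$. Keeping this part fixed, the argument above proves \eqref{cut}, without the term $2$, when $\phi_x^-$ and $\phi_x^+$ are replaced by $F(Y_0,\cdot)$ and $F^+(Y',\cdot)$. So it is enough to choose $\phi_x^-$ such that, with $\PB$-probability tending to one,
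\begin{equation}\label{osc}
F(Y_0,\cdot)-\phi_x^-\ \text{ has oscillation at most $1$ on }[Y_x-m^2,Y_x+m^2],
\end{equation}
and to do the same on the right.

Set $D(a,y)=F(a,y+1)-F(a,y)$. If $a<a'$, a path in the strip from $(0,a)$ to $(j,y+1)$ meets every path in the strip from $(0,a')$ to $(j,y)$. Exchanging their final parts shows that $D(a,y)$ is nonincreasing in $a$. We define
\[
\phi_x^-(0)=0,\qquad\phi_x^-(y+1)-\phi_x^-(y)=D(y,y).
\]
This function is $\F_{x-m}^-$-measurable and has $n$-periodic increments.

We use (P1)--(P3) with $\ell=\lfloor n^{1/2}\rfloor$ and $\epsilon=0.05$, so that the errors are $o(n^{0.8})$. With high probability, for all $x\in\X$,
\begin{equation}\label{Fg}
|F(a,y)-g(j,y-a)|\le n^{0.8}\quad\text{whenever }|y-a|\le2n.
\end{equation}
For the upper bound, take $\lfloor n^{0.6}\rfloor$ horizontal steps at each end and use (P3) in between, which keeps the path in the strip. The lower bound then follows from (P1) and (P2).

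The function $G(\theta)=g(1,\theta)$ is even and convex, and $G(2)\ge2G(0)$. Let $\theta_*$ be the largest number such that $G$ is $n^{-0.1}$-Lipschitz on $[0,\theta_*]$. Then $0\le\theta_*\le2$, and $G(\theta)\ge G(0)+n^{-0.1}(|\theta|-\theta_*)$ for all $\theta$. Split the period $[\tau_0',\tau_n']$ of $\gamma$ at $\tau_x'$. By (P2) and \eqref{length},
\begin{equation}\label{cheap}
x\Big[G\Big(\frac{Y_x-Y_0}{x}\Big)-G(0)\Big]=O(n\ell^{\epsilon-1/2}),
\end{equation}
so $|Y_x-Y_0|\le\theta_*x+n^{0.9}$. Lem.~\ref{lem: strip}, with width $n^{0.95}$ and slopes $\pm\theta_*$, improves this to $|Y_x-Y_0|\le\theta_*x-n^{0.95}$, with $\PB$-probability tending to one. On this event,
\begin{equation}\label{inside}
|y-Y_0|\le w\quad\text{for }|y-Y_x|\le m^2,\qquad\text{where }q=\lfloor n^{0.9}\rfloor\text{ and }w=\lfloor\theta_*j\rfloor-q.
\end{equation}
In particular, we need only consider those $x$ for which $w\ge0$.

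Let $O_y=D(y-w,y)-D(y+w,y)$, which is nonnegative and $n$-periodic in $y$. By monotonicity, \eqref{inside} implies $|D(Y_0,y)-D(y,y)|\le O_y$ for $|y-Y_x|\le m^2$. For any integer $b$, monotonicity, telescoping and \eqref{Fg} give
\begin{align*}
\sum_{y=b}^{b+q-1}O_y&\le\sum_{y=b}^{b+q-1}\big[D(b-w,y)-D(b+q+w,y)\big]\\
&\le2\big[g(j,w+q)-g(j,w)\big]+4n^{0.8}\le6n^{0.8},
\end{align*}
where we used $w+q\le\theta_*j$. So the sum of $O_y$ over a period is at most $7n^{0.9}$. The $\F_x^-$-measurable set
\[
\mathcal H_x=\Big\{y\bmod n:\sum_{|y'-y|\le m^2}O_{y'}>1\Big\}
\]
therefore has at most $7(2m^2+1)n^{0.9}\le n^{0.95}$ elements, with high probability. Replacing it by the empty set when it is larger, we get $\PB(Y_x\in\mathcal H_x)\to0$ from Lem.~\ref{lem: predict}. This proves \eqref{osc}.

On the right we repeat the argument with $F^+$, $Y'$ and the distances $n-x$ and $n-x-m$ in place of $F$, $Y_0$, $x$ and $j$. For \eqref{cheap} we split the period $[\tau_0,\tau_n]$ at $\tau_x'$, and we use Lem.~\ref{lem: predict} with the sign $+$. \qed

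\section{Resampling a slab}\label{sec: resample}

We now compare two ways of resampling the weights near column $x$. In the first, the new weights are independent of the old ones. In the second, the two sides are resampled separately, each conditioned on some information about the original geodesic. We show that when this information is small, the first way does at least as well as the second, up to a factor of two in probability.

Let $M$ be $m$ or $\lfloor\sqrt m\rfloor$, so that $M\ge n^{1/300}$. For $x\in\X$, let $V_x^-$ and $V_x^+$ be countably valued functions of $\omega$, each of which determines $Z_x$. Given an integer $R\le M/2$, divide $\Z$ into the \emph{blocks} $((i-1)R,iR]$. Let $J=(j^-,j^+]$ be the union of the block that contains $x$ and its two neighbors. Then $R\le|j^\pm-x|\le2R$.

Let $X_n^J$ be the passage time after the variables $\xi_e$ in the layers $J$ are replaced by independent copies. Obtain $\xi^-$ from $\xi$ by resampling the layers $(j^-,x]$ from their conditional law given $\F_{j^-}^-$ and $V_x^-$. Obtain $\xi^+$ by resampling the layers $(x,j^+]$ from their conditional law given $\F_{j^+}^+$ and $V_x^+$. We take these two to be independent given $(\omega,x)$, and set
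\[
\Delta^\pm=A_x^\pm(Z_x,\xi^\pm)-A_x^\pm(Z_x,\xi).
\]

\begin{proposition}\label{prop: resample}
Suppose that for both signs,
\begin{equation}\label{smallinfo}
\avg_xI\big(V_x^\pm;\F_x^\pm\mid\F_{x\pm M}^\pm\big)=o(\log n).
\end{equation}
For every $\eta>0$ and all large $n$, there is an integer $R\in[\sqrt M,M/2]$ such that
\[
\PB\big(E,\ \Delta^-+\Delta^+\le s+2\big)\le2\,\PB\big(E,\ X_n^J-X_n<s\big)+\eta
\]
for every real $s$ and every event $E$ that is determined by $(\omega,J)$.
\end{proposition}

\subsection{The drift and the choice of scale}

We give the definitions for one side of column $x$, and attach the sign to them only when needed. The layer of \emph{depth} $r\ge1$ is layer $x-r+1$ on the left and layer $x+r$ on the right. By adding independent Brownian bridges, realize each $\xi_e$ as the increment of a Brownian motion over a time interval of length one. Write $\hat\omega$ for $\omega$ together with these bridges. Concatenate the Brownian motions of the layers of depths $M,M-1,\dots,1$, in this order, into one Brownian motion $W$. We write $\int_e$ for the integral over the time interval that belongs to $e$.

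Apply Lem.~\ref{lem: follmer} to $W$, $V_x^\pm$ and $\F_{x\pm M}^\pm$. It gives a drift $u$ such that $B=W-\int u$ is a Brownian motion in the filtration generated by these three. Let $\pi$ be a minimizing system for $A_x^\pm(Z_x,\xi)$, chosen by a fixed rule. For $0\le r\le M$, define
\[
U_e=\int_e|u|,\qquad
\En(r)=\sum_{e:\ {\rm depth}\le r}\int_eu^2,\qquad
d(r)=1+\sum_{e\in\pi:\ {\rm depth}\le r}\lambda_eU_e.
\]
Thus $\En$ is the energy of the drift, and $d$ bounds the first-order cost of removing it. We have $U_e^2\le\int_eu^2$, and by \eqref{smallinfo},
\begin{equation}\label{energy}
\avg_x\EE\,\En(M)=o(\log n).
\end{equation}

To pay for second-order errors we also use a fixed drift. Let $z$ be $z_0$ on the left and $z_{2k}$ on the right, and let $i(e)$ be the larger of the $\ell^1$-distances from $z$ to the endpoints of $e$. For a constant $\delta>0$ and an edge $e$ on the given side, put $h_e=\delta/i(e)$ if $i(e)\le M^{1/3}$, and $h_e=0$ otherwise. An edge of depth $r$ has $i(e)\ge r$, and at most four edges of that depth share a value of $i(e)$. Hence
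\begin{equation}\label{hsum}
\sum_{e:\ {\rm depth}=r}h_e^2\le\frac{8\delta^2}r,\qquad\sum_eh_e^2\le8\delta^2\log n.
\end{equation}

\begin{lemma}\label{lem: scale}
There is $c_1>0$ with the following property. For every $\eta>0$ and integer $L\ge3$ there is $K\ge1$ such that, for all fixed $\delta,\epsilon_1\in(0,1)$ and all large $n$, some power $R\in[\sqrt M,M/2]$ of $L$ satisfies the following on both sides, with $\PB$-probability at least $1-\eta/3$:
\begin{align}
d(2R)&\le Kd(R/L),\label{G1}\\
\En(R/L)-\En(r-1)&\le\epsilon_1\log(R/r)\quad\text{for }1\le r\le R/L,\label{G2}\\
\En(M)&\le\epsilon_1\log n,\label{G3}\\
\sum_{e\in\pi}\lambda_eh_e&\ge c_1\delta\log n.\label{G4}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{energy}, \eqref{G3} holds with probability tending to one. For \eqref{G4}, number the edges of the main path of $\pi$ starting from $z$. There are at least $m$ of them, and the $i$-th has $h_e\ge\delta/i$ if $i\le M^{1/3}$. By Lem.~\ref{lem: standard}(a), the edges with numbers in $(2^p,2^{p+1}]$ contribute at least $c_{1/4}\delta/4$ whenever $\ell_0\le2^p\le M^{1/3}/2$. The number of such $p$ is of order $\log n$. So \eqref{G4} holds with probability tending to one.

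Now choose $R=L^k$ uniformly among the powers of $L$ in $[\sqrt M,M/2]$. There are at least $\log n/(900\log L)$ of them. When \eqref{G3} holds, $1\le d(r)\le1+(\#\pi\cdot\En(M))^{1/2}\le n$. The function $d$ is nondecreasing, and the intervals $(L^{k-1},2L^k]$ cover no point more than twice. Therefore
\[
\sum_k\log\frac{d(2L^k)}{d(L^{k-1})}\le2\log n,
\]
and \eqref{G1} fails for a fraction at most $1800\log L/\log K$ of the values of $k$. We take $K$ so that this is less than $\eta/10$.

For \eqref{G2}, let $b_0=\En(1)$ and $b_i=\En(L^i)-\En(L^{i-1})$ for $i\ge1$. If \eqref{G2} fails at $r\in(L^{i-1},L^i]$, then $0\le i\le k-1$ and
\[
b_i+\dots+b_{k-1}>\epsilon_1(k-i).
\]
So $k-1$ lies in an interval of integers on which the average of $(b_i)$ exceeds $\epsilon_1$. The union of these intervals has a subcover with overlap at most two, so it has at most $2\En(M)/\epsilon_1$ elements. By \eqref{energy}, the expected fraction of such $k$ tends to zero. Averaging over $k$ gives one deterministic $R$ that works for both sides.
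\end{proof}

\subsection{Proof of Prop.~\ref{prop: resample}}

Choose $L\ge3$ with $6L^{-1/4}\le\eta/3$, and take $K$ from Lem.~\ref{lem: scale}. Next choose $\delta$, and then $\epsilon_1$, so small that
\begin{equation}\label{constants}
16\delta^2+19K^2\epsilon_1<\min\{1/4,\ c_1\delta/2\}.
\end{equation}
Finally, take $R$ from Lem.~\ref{lem: scale}. For large $n$, the drift $h$ vanishes at depths greater than $R/L$.

We realize $\xi^\pm$ as follows. On each side, keep $W$ until the time at which the layers of $J$ begin. Resample the rest of it from its conditional law given this past, $\F_{x\pm M}^\pm$ and $V_x^\pm$. Do this independently on the two sides. From now on, $u$, $B$, $U_e$, $\pi$, $\lambda_e$, $\En$ and $d$ are computed from the resampled motion. This construction has two properties.
\begin{itemize}
\item On each side, the joint law of $W$, $V_x^\pm$ and the data in $\F_{x\pm M}^\pm$ is unchanged. So each side satisfies \eqref{G1}--\eqref{G4} with the same probability as before. The proof of Lem.~\ref{lem: scale} bounds the sum of the two failure probabilities, so this sum is still at most $\eta/3$.
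\item Given $(\hat\omega,x)$, the increments of $B^-$ and $B^+$ over the layers of $J$ are independent Brownian motions.
\end{itemize}
Let $\mathsf G$ be the event that \eqref{G1}--\eqref{G4} hold on both sides, that \eqref{cut} holds for $(\omega,x)$, and that $\Delta^-+\Delta^+\le s+2$. Let $\mathsf G^-$ be the part of $\mathsf G$ on which $d^-(2R)\ge d^+(2R)$, and let $\mathsf G^+$ be the rest.

We bound the probability of $\mathsf G^-$ by building a new environment $\xi'$, equal to $\xi$ outside $J$. In the layers $(x,j^+]$, let $\xi_e'$ be the increment of $B^+$. On the left, define a drift on the time interval of $e$ by
\[
v=\begin{cases}2K|u|+h_e&\text{if $e$ has depth at most }R/L,\\0&\text{otherwise.}\end{cases}
\]
Stop $v$ as in Lem.~\ref{lem: stop}, applied conditionally on $(\hat\omega,x)$. In the layers $(j^-,x]$, let $\xi_e'$ be the increment of $B^--\int v$, with the stopped drift.

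First we show that $\xi'$ has a small passage time. On $\mathsf G^-$, \eqref{G2}, \eqref{hsum} and \eqref{constants} give, for $1\le r\le R/L$,
\[
\sum_{e:\ {\rm depth}\ge r}\int_ev^2\le(8K^2\epsilon_1+16\delta^2)\log(R/r)<\tfrac14\log(R/r).
\]
Here we used $\sum_{i=r}^{R/L}1/i\le\log(R/r)$. So, apart from an event of conditional probability at most $L^{-1/4}$, the drift is not stopped on $\mathsf G^-$. In that case, for a left edge in $J$,
\[
\xi_e'-\xi_e^-\le U_e-2KU_e\mathbf1_{\{{\rm depth}\le R/L\}}-h_e,\qquad|\xi_e'-\xi_e^-|\le3KU_e+h_e,
\]
while $|\xi_e'-\xi_e^+|\le U_e$ for a right edge in $J$. We evaluate the systems $\pi^-$ and $\pi^+$ in $\xi'$ using \eqref{taylor}. By \eqref{G1}, \eqref{G4} and the definition of $\mathsf G^-$, the first-order terms add up to at most
\[
d^-(2R)+d^+(2R)-2K\big(d^-(R/L)-1\big)-c_1\delta\log n\le2K-c_1\delta\log n.
\]
By \eqref{G3} and \eqref{hsum}, the second-order terms add up to at most $(19K^2\epsilon_1+16\delta^2)\log n$. So for large $n$, by \eqref{constants},
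\[
\sum_\pm A_x^\pm(Z_x,\xi')\le\sum_\pm A_x^\pm(Z_x,\xi^\pm)-5.
\]
Now \eqref{cut} gives $X_n(\xi')-X_n(\xi)\le\Delta^-+\Delta^+-3<s$. We conclude that
\begin{equation}\label{planted}
\PB(\mathsf G^-\mid\hat\omega,x)\le\PB\big(X_n(\xi')-X_n(\xi)<s\mid\hat\omega,x\big)+L^{-1/4}.
\end{equation}

Next we show that $\xi'$ looks like an independent resampling once $x$ is averaged. Fix $\hat\omega$ and a block contained in $\X$. The interval $J$ is the same for all $x$ in the block. Let $\rho_x$ be the density of the conditional law of $\xi'$ on the layers $J$, with respect to standard Gaussian measure. To the right of $x$, the variables $\xi_e'$ are standard Gaussian and independent of those to the left. So $\rho_x$ depends only on the layers $\le x$. By Lem.~\ref{lem: stop}, its marginal on the layers $\le x-r+1$ is at most $(R/r)^{1/2}$ for $1\le r\le R/L$. For $r>R/L$ this marginal equals one. By Lem.~\ref{lem: mixture}, the average of $\rho_x$ over the block is within $2L^{-1/4}$ of one in $L^1$. Averaging \eqref{planted} over the block therefore gives
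\[
\PB(\mathsf G^-\mid\hat\omega,J)\le\PB(X_n^J-X_n<s\mid\hat\omega,J)+3L^{-1/4}.
\]
Exchanging left and right gives the same bound for $\mathsf G^+$. We add the two bounds and integrate over $E$. The failure of \eqref{cut}, and the blocks that are not contained in $\X$, have probability $o(1)$. The total error is thus at most $6L^{-1/4}+\eta/3+o(1)\le\eta$. \qed

\section{Proofs of main results}\label{sec: proofs}

\subsection{Proof of Thms.~\ref{main} and \ref{point}}

Suppose that the conclusion fails for one of the four problems. Then for each $k\ge3$ there are arbitrarily large $n$ (and vectors $\bv$, in the point-to-point case) for which the quantiles of $X_n$ of orders $1/k$ and $1-1/k$ differ by at most $n^{1/k}$. So \eqref{conc} holds along a subsequence with $\sigma_n=n^{o(1)}$, and the last two sections apply. Write $A_x^\pm=A_x^\pm(Z_x,\xi)$ and $M'=\lfloor\sqrt m\rfloor$.

We first show that the left and right times are each concentrated, in the sense that
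\begin{equation}\label{entropyA}
\avg_xH\big(\lfloor A_x^\pm\rfloor\ \big|\ Z_x,\F_{x\pm M'}^\pm\big)=o(\log n).
\end{equation}
Fix $\eta\in(0,1)$. By \eqref{info}, Prop.~\ref{prop: resample} applies with $M=m$ and $V_x^\pm=Z_x$. Take $E$ to be the whole space and $s=-\sigma_n$. The variables $X_n^J$ and $X_n$ have the same law, so $\PB(X_n^J-X_n<-\sigma_n)\to0$ by \eqref{conc}. Hence, for large $n$,
\[
\PB(\Delta^-+\Delta^+\le-\sigma_n)\le2\eta.
\]
Given $x$, $Z_x$ and $\F_{j^\pm}^\pm$, the variables $A_x^\pm$ and $A_x^\pm+\Delta^\pm$ are i.i.d. It follows that $\Delta^\pm$ is symmetric. It also follows that $\PB(\Delta^+\le0\mid\omega,x)$ is a conditional distribution function evaluated at its own variable, so it is at most $\sqrt\eta$ with probability at most $\sqrt\eta$. As $\Delta^-$ and $\Delta^+$ are independent given $(\omega,x)$, we get
\[
\PB(|\Delta^-|\ge\sigma_n)\le2\,\PB(\Delta^-\le-\sigma_n)\le2\Big(\sqrt\eta+\frac{2\eta}{\sqrt\eta}\Big)=6\sqrt\eta.
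\]
Thus the integer $N_x=\lfloor A_x^-+\Delta^-\rfloor-\lfloor A_x^-\rfloor$ satisfies $|N_x|\le\sigma_n+1$ with $\PB$-probability at least $1-6\sqrt\eta$. We always have $|N_x|\le n$, by \eqref{taylor} and because a system has $o(n)$ edges. By conditional independence,
\[
\avg_xH\big(\lfloor A_x^-\rfloor\ \big|\ Z_x,\F_{j^-}^-\big)\le\avg_xH(N_x)\le\log2+\log(2\sigma_n+3)+6\sqrt\eta\log(2n+1).
\]
Since $R\ge M'$, we have $\F_{j^-}^-\subset\F_{x-M'}^-$, and further conditioning reduces entropy. As $\eta$ is arbitrary, this proves \eqref{entropyA} on the left. The proof on the right is the same.

We now apply Prop.~\ref{prop: resample} a second time, with
\[
M=M',\qquad V_x^\pm=\big(Z_x,\lfloor A_x^\pm\rfloor\big),\qquad\eta=1/10.
\]
Condition \eqref{smallinfo} follows from \eqref{info} and \eqref{entropyA} by the chain rule. This time the conditional resampling preserves $\lfloor A_x^\pm\rfloor$, so $\Delta^-+\Delta^+\le2$ almost surely. Take $s=0$ and
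\[
E=\big\{\PB(X_n^J<X_n\mid\omega,J)\le1/4\big\}.
\]
The proposition gives $\PB(E)\le\frac12\PB(E)+\frac1{10}$, that is, $\PB(E)\le1/5$. On the other hand, given $J$, $(\alpha,\beta)$ and the variables outside $J$, the times $X_n$ and $X_n^J$ are i.i.d. The event $E$ occurs whenever $X_n$ is at most the lower quartile of their common conditional law. So $\PB(E)\ge1/4$. This contradiction proves both theorems. \qed

\subsection{Proof of Thm.~\ref{torus}}

We may assume $\epsilon<1/8$. If the theorem fails, then, taking quantiles as above, \eqref{conc} holds along a subsequence with $\sigma_n=n^{1/8-\epsilon}$. By Assumption~\ref{curv} and convexity, $G(\theta)-G(0)\ge c\min\{\theta^2,|\theta|\}$ for all $\theta$. The estimate \eqref{cheap} used only (P2) and \eqref{length}, so we may apply it with $\ell=\lfloor n^{1-\epsilon}\rfloor$. Its right side is then $O(n^{1/2+3\epsilon/2})$. It follows that with high probability,
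\[
|Y_x-Y_0|\le w:=n^{3/4+\epsilon}\quad\text{for all }x\in\X.
\]
Since $\sigma_n=o(\sqrt{n/w}/\log n)$, this contradicts Lem.~\ref{lem: strip} with $\theta=0$. \qed

\appendix

\section{Gaussian drift lemmas}

Here we collect the three facts used in Sec.~\ref{sec: resample}. The first rests on a theorem of F\"ollmer \cite{Fo}; see \cite[Thm.~2]{L}. It states that if a probability measure $\mu$ on $C[0,t_1]$ is absolutely continuous with respect to Wiener measure, then there is a progressively measurable process $u$ such that, under $\mu$, the coordinate process minus $\int u$ is a Brownian motion in the canonical filtration, and the relative entropy of $\mu$ equals $\frac12\EE_\mu\int_0^{t_1}u^2$.

\begin{lemma}\label{lem: follmer}
Let $W$ be a Brownian motion on $[0,t_1]$, let $\mathcal G$ be generated by a random vector independent of $W$, and let $V$ be countably valued. There is a process $u$, progressively measurable for the filtration $\mathcal G\vee\sigma(V)\vee\sigma(W_s:s\le t)$, such that $W-\int u$ is a Brownian motion in this filtration and
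\[
\EE\int_0^{t_1}u^2=2I(V;W\mid\mathcal G).
\]
\end{lemma}

\begin{proof}
The conditional law of $W$ given $\mathcal G$ and $V=\zeta$ has density $\PP(V=\zeta\mid\mathcal G,W)/\PP(V=\zeta\mid\mathcal G)$ with respect to Wiener measure. The mean of its relative entropy is $I(V;W\mid\mathcal G)$. Apply F\"ollmer's theorem to this law. The drift is the integrand in the stochastic integral representation of the martingale $\PP(V=\zeta\mid\mathcal G,W_s:s\le t)$, divided by this martingale, so it is jointly measurable.
\end{proof}

The second lemma stops a drift before its likelihood ratio becomes large. Let $L\ge3$, and let $R$ be a multiple of $L$. Suppose that $[0,t_1]$ is divided into consecutive intervals, labelled by depths that decrease to $1$, and let $t_r$ be the end of the interval of depth $r$.

\begin{lemma}\label{lem: stop}
Let $B$ be a Brownian motion in some filtration, and let $v$ be progressively measurable with $\int_0^{t_1}v^2<\infty$ almost surely. There is a stopping time $S\le t_1$ with the following properties.
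\begin{enumerate}
\item For $1\le r\le R/L$, the law of $(B_t-\int_0^{t\wedge S}v)_{t\le t_r}$ has density at most $(R/r)^{1/2}$ with respect to Wiener measure.
\item Outside an event of probability at most $L^{-1/4}$, we have $S=t_1$ whenever $\int_0^{t_r}v^2<\frac14\log(R/r)$ for all $1\le r\le R/L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N_t=\exp(-\int_0^tv\,dB-\frac12\int_0^tv^2)$, and let $r(t)$ be the smaller of $R/L$ and the depth at time $t$. Let $S$ be the first time at which $N_t\ge L^{1/4}$ or $\int_0^tv^2\ge\frac14\log(R/r(t))$, and let $S=t_1$ if there is no such time. Since $N$ is a nonnegative supermartingale, it reaches $L^{1/4}$ with probability at most $L^{-1/4}$. This gives (2).

Put $\Lambda_t=N_{t\wedge S}\exp(\int_0^{t\wedge S}v^2)$. The stopped drift has bounded energy, so $1/\Lambda$ is a martingale. By Girsanov's theorem, $B_t-\int_0^{t\wedge S}v$ is a Brownian motion under $\Lambda_{t_1}^{-1}\,d\PP$. Up to time $t_r$, the density of $\PP$ with respect to this measure is
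\[
\Lambda_{t_r}\le L^{1/4}(R/r)^{1/4}\le(R/r)^{1/2}.
\]
This gives (1).
\end{proof}

The last lemma says that such a drift is hard to detect if its position is random.

\begin{lemma}\label{lem: mixture}
Consider a product probability measure whose factors, called layers, are indexed by an interval of integers. For $x$ in a block of $R$ consecutive integers, let $\rho_x$ be a probability density that depends only on the layers $\le x$. Suppose that its conditional expectation given the layers $\le x-r+1$ is at most $(R/r)^{1/2}$ for $1\le r\le R/L$, and equals one for $r>R/L$. Then
\[
\EE\Big|\frac1R\sum_x\rho_x-1\Big|\le2L^{-1/4}.
\]
\end{lemma}

\begin{proof}
Let $x\le x'$ and $r=x'-x+1$. Conditioning on the layers $\le x$ shows that $\EE\rho_x\rho_{x'}$ is at most $(R/r)^{1/2}$ if $r\le R/L$, and equals one otherwise. Therefore
\[
\EE\Big(\frac1R\sum_x\rho_x-1\Big)^2\le\frac2R\sum_{r=1}^{R/L}\Big(\frac Rr\Big)^{1/2}\le4L^{-1/2}.\qedhere
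\]
\end{proof}

\end{document}
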